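\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\vp}{\varepsilon}
\newcommand{\sz}{\mathrm{Sz}}
\newcommand{\dz}{\mathrm{Dz}}
\newcommand{\id}{\mathrm{id}}

\title{The uniform structure of $L_p(X)$ and of Rosenthal's space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\allowdisplaybreaks

\begin{abstract}
We prove that $L_p$ and $\ell_p(\ell_2)$ are not uniformly homeomorphic if $1\le p<\infty$ and $p\ne2$. More generally, for a separable Banach space $X\neq\{0\}$, the spaces $L_p(X)$ and $\ell_p(X)$ are not uniformly homeomorphic whenever
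\[
\begin{cases}
1\le p<2 &\text{and $X$ has type $s>p$, or}\\
2<p<\infty, &\text{$\sz(X)\le\omega$ and $X$ has cotype $q<p$.}
\end{cases}
\]
We also prove that, for $2<p<\infty$, every Banach space which is uniformly homeomorphic to Rosenthal's space $X_p$ is linearly isomorphic to it. In particular, $X_p$ is not uniformly homeomorphic to $\ell_p\oplus\ell_2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be real Banach spaces. They are {\em uniformly homeomorphic} if there is a bijection between them which is uniformly continuous in both directions. The space $X$ has a {\em unique uniform structure} if every Banach space uniformly homeomorphic to $X$ is linearly isomorphic to $X$. For $L\ge1$, a map $f:X\to Y$ is {\em $L$-coarse Lipschitz} if
\[
\|f(x)-f(x')\|\le L\max\{\|x-x'\|,1\}\quad\text{for all }x,x'\in X .
\]
If moreover $\|f(x)-f(x')\|\ge L^{-1}\|x-x'\|-L$ for all $x,x'$, then $f$ is a {\em coarse Lipschitz embedding} with constant $L$. Uniformly continuous maps are coarse Lipschitz \cite[Proposition 1.11]{BL}, so uniform homeomorphisms are coarse Lipschitz embeddings. We write $L_p=L_p[0,1]$. The following theorem collects the classical results on the uniform classification of $L_p$ and its complemented subspaces.

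\begin{thm}\label{T:1.1}
Let $1<p<\infty$ and $p\ne2$.

{\em (i)} \cite{Bo,Go} $\ell_p$ and $L_p$ are not uniformly homeomorphic.

{\em (ii)} \cite{JLS} $\ell_p$ has a unique uniform structure.

{\em (iii)} \cite{KR} $\ell_p(\ell_2)$ does not coarse Lipschitz embed into $\ell_p\oplus\ell_2$.
\end{thm}

For $p=1$ statement (i) is due to Enflo, see \cite[Chapter 10]{BL}. Whether $\ell_p\oplus\ell_2$ and $L_p$ have unique uniform structures is Problem 1 of the survey \cite{GLZ}.

One of the main invariants of this theory is the Szlenk index. Fix $\vp>0$, remove from $B_{X^*}$ all relatively weak$^*$-open sets of diameter less than $\vp$, and repeat this transfinitely. The {\em Szlenk index} $\sz(X)$ is the supremum over $\vp$ of the number of steps needed to reach the empty set. If only weak$^*$-slices are removed, one obtains the {\em weak$^*$-dentability index} $\dz(X)$. Godefroy, Kalton and Lancien \cite{GKL} proved that, among separable spaces, the condition $\sz(X)\le\omega$ is preserved by uniform homeomorphisms. The book \cite{BaL} gives a recent account of this circle of ideas.

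H\'ajek and Schlumprecht \cite{HS} found the optimal upper estimate for the Szlenk index of the Bochner space $L_p(X)$, $1<p<\infty$. Together with the lower estimate of Lancien \cite{La2}, it gives
\begin{equation}\label{E:1.1}
\dz(X)\le\sz(L_p(X))\le\omega^2\quad\text{if $X$ is separable and }\sz(X)\le\omega .
\end{equation}
For such $X$ we have $\sz(\ell_p(X))\le\omega$ by \cite{Br}, and $\dz(X)\le\omega$ holds if and only if $X$ is superreflexive \cite{La1}. So the Szlenk index separates $L_p(X)$ from $\ell_p(X)$ exactly when $X$ is not superreflexive. Our first result treats the superreflexive case, where both indices equal $\omega$.

\begin{thm}\label{T:1.2}
Let $X$ be a Banach space.

{\em (i)} If $1\le p<2$ and $X$ has type $s$ for some $s>p$, then $L_p$ does not coarse Lipschitz embed into $\ell_p(X)$.

{\em (ii)} If $2<p<\infty$ and $X$ is superreflexive and has cotype $q$ for some $q<p$, then no Banach space containing a complemented copy of $L_p$ is uniformly homeomorphic to $\ell_p(X)$.

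In particular, $L_p$ and $\ell_p(\ell_2)$ are not uniformly homeomorphic if $1\le p<\infty$ and $p\ne2$.
\end{thm}

\begin{cor}\label{C:1.3}
Let $X\ne\{0\}$ be separable. Assume either that $1\le p<2$ and $X$ has type $s>p$, or that $2<p<\infty$, $\sz(X)\le\omega$ and $X$ has cotype $q<p$. Then $L_p(X)$ and $\ell_p(X)$ are not uniformly homeomorphic.
\end{cor}

The case $X=\mathbb R$ is the theorem of Enflo, Bourgain and Gorelik.

Our second result concerns Rosenthal's space. Let $2<p<\infty$ and let $w=(w_n)$ be a bounded sequence of positive numbers. Then $X_{p,w}$ is the space of all real sequences $x$ for which
\[
\|x\|=\big(\|x\|_p^p+|x|_w^p\big)^{1/p}<\infty,\quad\text{where }
|x|_w=\Big(\sum_n w_n^2x_n^2\Big)^{1/2}.
\]
It is isometric to a subspace of $\ell_p\oplus_p\ell_2$. Rosenthal \cite{Ro} proved that the spaces $X_{p,w}$ with
\begin{equation}\label{E:1.2}
\sum_{w_n<\vp}w_n^{2p/(p-2)}=\infty\quad\text{for every }\vp>0
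\end{equation}
are all isomorphic to one space $X_p$. This space is isomorphic to a complemented subspace of $L_p$, and it is not isomorphic to any of $\ell_p$, $\ell_p\oplus\ell_2$, $\ell_p(\ell_2)$ and $L_p$. Each of $X_p$ and $\ell_p\oplus\ell_2$ embeds linearly into the other, so no obstruction to embeddings can tell these two spaces apart.

\begin{thm}\label{T:1.4}
For $2<p<\infty$ the space $X_p$ has a unique uniform structure.
\end{thm}

\begin{cor}\label{C:1.5}
Let $2<p<\infty$.

{\em (i)} No two of the spaces $\ell_p$, $\ell_p\oplus\ell_2$, $X_p$, $\ell_p(\ell_2)$ and $L_p$ are uniformly homeomorphic.

{\em (ii)} A Banach space with an unconditional basis which is uniformly homeomorphic to $\ell_p\oplus\ell_2$ is isomorphic to $\ell_p\oplus\ell_2$.
\end{cor}

To our knowledge, the pairs $\big(L_p,\ell_p(\ell_2)\big)$ and $\big(X_p,\ell_p\oplus\ell_2\big)$ had not been distinguished in the uniform category before. These results do not solve Problem 1 of \cite{GLZ}. In particular, we cannot remove the unconditional basis from Corollary \ref{C:1.5} (ii). At the end of the paper we say which linear statement would remove it.

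\section{Proof of the main results}\label{S:2}

We collect the ingredients first and give the proofs of the theorems at the end of the section. There are two main steps. The first, Lemma \ref{L:2.1}, finds a large ball on which a coarse Lipschitz map into a Hilbert space is almost constant in prescribed directions. For Theorem \ref{T:1.2} this, or Lemma \ref{L:2.4} if $p<2$, reduces the problem to finitely many summands of $\ell_p(X)$. We have no control of their number, and the second step, Lemma \ref{L:2.5}, uses concentration of measure to make it irrelevant. For Theorem \ref{T:1.4} we apply Lemma \ref{L:2.1} to a homeomorphism and to its inverse, in order to carry weakly null sequences from one space to the other.

All balls $B(x,r)$ are closed. For a finite set $I\subset\N$ we let $P_I$ be the natural projection of $\ell_p(X)$ onto $\ell_p^I(X)$. The symbol $\E$ denotes the average with respect to uniformly distributed variables.

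We use the metric forms of type and cotype. By a theorem of Pisier \cite{Pi}, if $X$ has type $s_0$ and $1<s<s_0$, then there is a constant $T$ such that for all $n$ and all $G:\{-1,1\}^n\to X$
\begin{equation}\label{E:2.1}
\E\|G(\theta)-G(-\theta)\|^s\le T^s\sum_{j=1}^n\E\|G(\theta)-G(\theta^j)\|^s,
\end{equation}
where $\theta^j$ is $\theta$ with the $j$-th sign changed. By a theorem of Mendel and Naor \cite{MN}, if $X$ has cotype $q$, then there is a constant $\Gamma$ with the following property. For every $n$ there is an even $N$ such that for all $G:\Z_N^n\to X$
\begin{equation}\label{E:2.2}
\sum_{j=1}^n\E\big\|G\big(\theta+\tfrac N2e_j\big)-G(\theta)\big\|^q\le\Gamma^qN^q\,\E\|G(\theta+\epsilon)-G(\theta)\|^q,
\end{equation}
where $\theta\in\Z_N^n$ and $\epsilon\in\{-1,0,1\}^n$.

Let $U\ne\{0\}$ be a Banach space. For $h\in S_U$, $u\in B_U$ and $\tau>0$ we put
\[
\nu_\tau(h,u)=\frac1\tau\Big(\frac{\|h+\tau u\|^2+\|h-\tau u\|^2}2-1\Big)^{1/2}.
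\]
If $\rho$ is the modulus of smoothness of $U$ and $h^*$ is a norming functional of $h$, then
\begin{equation}\label{E:2.3}
\|h+v\|\le 1+h^*(v)+2\rho(\|v\|)\quad\text{for all }v\in U,
\end{equation}
because $\|h-v\|\ge1-h^*(v)$.

The next lemma combines Enflo's method of approximate midpoints with the affine approximation argument of Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}. It is a large scale relative of the results on almost Fr\'echet differentiability in \cite{JLPS}. It is important for us that the conclusion holds at every point of a ball, and that this ball can be found inside any given large ball.

\begin{lem}\label{L:2.1}
Let $U$ be uniformly smooth, $L\ge1$, $0<\tau\le\frac12$ and $\delta>0$. There is $\beta>0$ with the following property. Let $F$ be an $L$-coarse Lipschitz map from $U$ into a Hilbert space, and let $R\ge1/\beta$. Then every ball of radius $R$ in $U$ contains a ball $B(m,r)$ with $r\ge\beta R$ such that, for some $h\in S_U$,
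\begin{equation}\label{E:2.4}
\|F(x+ru)-F(x)\|\le\big(L\nu_\tau(h,u)+\delta\big)r
\end{equation}
for all $x\in B(m,r)$ and $u\in B_U$.
\end{lem}

\begin{proof}
By uniform smoothness we can choose $\sigma\in(0,\frac12]$ and $\eta>0$ with
\begin{equation}\label{E:2.5}
32L\big(\eta+L\rho(\sigma)\big)\le\delta^2\tau^2\sigma .
\end{equation}
Fix an integer $J\ge2L/\eta$ and put $\beta=\tau(\sigma/16)^J$. Let $B(x_0,R)$ be given, with $R\ge1/\beta$. For $0\le i\le J$ put $R_i=2^{i-J}R$, $l_i=(\sigma/8)^iR_0$ and
\[
S_i=\sup\Big\{\frac{\|F(x)-F(x')\|}{\|x-x'\|}:\ x,x'\in B(x_0,R_i),\ \|x-x'\|\ge l_i\Big\}.
\]
Since $l_J=\beta R/\tau\ge1$, we have $0\le S_0\le\dots\le S_J\le L$. Hence $S_{i+1}-S_i\le\eta/2$ for some $i<J$. Put $\Lambda=S_{i+1}$ and choose $a,b\in B(x_0,R_i)$ with
\[
\|b-a\|\ge l_i\quad\text{and}\quad\|F(b)-F(a)\|\ge(\Lambda-\eta)\|b-a\|.
\]
Write $a=m-Dh$ and $b=m+Dh$ with $h\in S_U$, so that $l_i/2\le D\le R_i$. Put $\lambda=\sigma D/2$ and $r=\tau\lambda$. Then $\lambda\ge2l_{i+1}$, hence $r\ge\tau l_J=\beta R$, and
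\[
B(m,r)\subset B(m,\sigma D)\subset B(x_0,R_{i+1})\subset B(x_0,R).
\]

Let $z$ be a unit vector with $\langle z,F(b)-F(a)\rangle=\|F(b)-F(a)\|$, and put $\phi=\langle z,F(\cdot)\rangle$. If $\|v\|\le\sigma D$, then the distances from $m+v$ to $a$ and to $b$ are at least $D/2\ge l_{i+1}$. The definition of $\Lambda$ and \eqref{E:2.3} give
\begin{align*}
\phi(m+v)&\le\phi(a)+\Lambda\big(D+h^*(v)+2D\rho(\sigma)\big),\\
\phi(m+v)&\ge\phi(a)+2D(\Lambda-\eta)-\Lambda\big(D-h^*(v)+2D\rho(\sigma)\big).
\end{align*}
Thus, with $E=2D(\eta+L\rho(\sigma))$,
\begin{equation}\label{E:2.6}
\big|\phi(m+v)-\phi(a)-\Lambda D-\Lambda h^*(v)\big|\le E\quad\text{if }\|v\|\le\sigma D .
\end{equation}

Now let $x\in B(m,r)$ and $u\in B_U$. The points $x\pm\lambda h$ and $x+ru$ lie in $B(m,\sigma D)$. Put $y_\pm=F(x\pm\lambda h)$. By \eqref{E:2.6} we have $\frac12\|y_+-y_-\|\ge\Lambda\lambda-E$, and therefore
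\[
\tfrac14\|y_+-y_-\|^2\ge\Lambda^2\lambda^2-2\Lambda E\lambda .
\]
(If $\Lambda\lambda<E$, the right hand side is not positive.) The distances from $x+ru$ to $x\pm\lambda h$ equal $\lambda\|h\mp\tau u\|\ge\lambda/2\ge l_{i+1}$. Hence the parallelogram law yields
\begin{align*}
\Big\|F(x+ru)-\frac{y_++y_-}2\Big\|^2
&\le\Lambda^2\lambda^2\big(1+\tau^2\nu_\tau(h,u)^2\big)-\tfrac14\|y_+-y_-\|^2\\
&\le L^2r^2\nu_\tau(h,u)^2+2LE\lambda .
\end{align*}
We use this for $u$ and for $0$, and obtain
\[
\|F(x+ru)-F(x)\|\le Lr\nu_\tau(h,u)+(8LE\lambda)^{1/2}.
\]
Finally, $8LE\lambda\le\delta^2r^2$ by \eqref{E:2.5}.
\end{proof}

We need two special cases. Recall that $\ell_p(X)$ is uniformly smooth if $1<p<\infty$ and $X$ is uniformly smooth.

\begin{cor}\label{C:2.2}
Let $2<p<\infty$, let $X\neq\{0\}$ be uniformly smooth, and let $F$ be a coarse Lipschitz map from $\ell_p(X)$ into a Hilbert space. For every $\delta>0$ there are arbitrarily large $r$ for which one can find $m\in\ell_p(X)$ and a finite set $I\subset\N$ such that
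\[
\|F(y+u)-F(y)\|\le\delta r\quad\text{if $y\in B(m,r)$, $\|u\|\le r$ and $P_Iu=0$.}
\]
\end{cor}

\begin{proof}
Let $F$ be $L$-coarse Lipschitz and choose $\tau\le\frac12$ with $L(2^p\tau^{p-2})^{1/2}\le\delta/2$. Apply Lemma \ref{L:2.1} with $\delta/2$ to a large ball, and choose $I$ with $\|h-P_Ih\|\le\tau$. If $\|u\|\le1$ and $P_Iu=0$, then $\|h\pm\tau u\|^p\le1+(2\tau)^p$. Since $p>2$, the same bound holds for $\|h\pm\tau u\|^2$. Thus $\nu_\tau(h,u)^2\le2^p\tau^{p-2}$.
\end{proof}

\begin{cor}\label{C:2.3}
Let $2<p<\infty$ and $c_p=2^{p/4}$. Let $U\neq\{0\}$ be a closed subspace of some $X_{p,v}$, let $L\ge1$ and $\delta>0$. There is $\beta>0$ with the following property. If $F$ is an $L$-coarse Lipschitz map from $U$ into a Hilbert space and $R\ge1/\beta$, then every ball of radius $R$ in $U$ contains a ball $B(m,r)$ with $r\ge\beta R$ such that
\[
\limsup_n\|F(x+u_n)-F(x)\|\le c_pL\limsup_n|u_n|_v+\delta r
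\]
for every $x\in B(m,r)$ and every weakly null sequence $(u_n)$ in $rB_U$.
\end{cor}

\begin{proof}
The space $U$ is uniformly smooth. Let $h\in S_U$, let $(u_n)\subset B_U$ be weakly null and let $\tau\le\frac12$. Then
\[
\|h\pm\tau u_n\|^p\le\|h\|_p^p+\tau^p+\big(|h|_v^2+\tau^2|u_n|_v^2\big)^{p/2}+o(1).
\]
By convexity, $(a+b)^{p/2}\le a^{p/2}+2^{p/2}b$ for $a,b\in[0,1]$. So the right hand side is at most $1+\tau^p+c_p^2\tau^2|u_n|_v^2+o(1)$, and this also bounds $\|h\pm\tau u_n\|^2$. It follows that
\[
\limsup_n\nu_\tau(h,u_n)\le\tau^{p/2-1}+c_p\limsup_n|u_n|_v .
\]
Choose $\tau$ with $L\tau^{p/2-1}\le\delta/2$ and apply Lemma \ref{L:2.1} with $\delta/2$.
\end{proof}

For $p<2$ the role of Corollary \ref{C:2.2} is played by the following form of the midpoint argument of Enflo and Bourgain \cite{Bo}.

\begin{lem}\label{L:2.4}
Let $1\le p<2$ and let $g:L_p\to\ell_p(X)$ be a coarse Lipschitz embedding. For every $\delta>0$ there are arbitrarily large $t$ for which one can find $m,h\in L_2$ and a finite set $I\subset\N$ such that
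\[
\|(\id-P_I)g(m+tu)\|\le\delta t\quad\text{if $u\in L_2$, $\|u\|_2=1$ and $u\perp h$.}
\]
\end{lem}

\begin{proof}
Let $L$ be a constant for $g$, and choose $\tau\le\frac12$ with $5L\tau^{2/p-1}\le\delta/2$. For $D\ge1$ put
\[
\Lambda_D=\sup\Big\{\frac{\|g(x)-g(x')\|}{\|x-x'\|_2}:\ x,x'\in L_2,\ \|x-x'\|_2\ge D\Big\}.
\]
These numbers are nonincreasing in $D$ and at most $L$. Using constant functions we see that $\Lambda_D\ge1/L$. Fix $D_0$ such that $\Lambda=\Lambda_{D_0}$ satisfies $(1-\tau^2)\Lambda<\inf_D\Lambda_D$. Then for arbitrarily large $D\ge D_0$ there are $a=m-Dh$ and $b=m+Dh$ in $L_2$ with $\|h\|_2=1$ and
\[
\|g(b)-g(a)\|\ge2(1-\tau^2)\Lambda D .
\]
Choose $I$ such that $(\id-P_I)g(a)$ and $(\id-P_I)g(b)$ have norm at most $1$. Put $t=\tau D$ and $x=m+tu$, with $u$ as in the statement.

Both $\|g(x)-g(a)\|$ and $\|g(x)-g(b)\|$ are at most $\Lambda D(1+\tau^2)^{1/2}$. For one of the points $a,b$, say for $a$, we have
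\[
\|P_I(g(x)-g(a))\|\ge(1-\tau^2)\Lambda D-1\ge(1-2\tau^2)\Lambda D,
\]
provided $D$ is large. Hence
\[
\|(\id-P_I)(g(x)-g(a))\|^p\le\Lambda^pD^p\big(1+\tau^2-(1-2\tau^2)^p\big)\le5\tau^2L^pD^p .
\]
So $\|(\id-P_I)g(x)\|\le1+5L\tau^{2/p-1}t$, which is at most $\delta t$ for large $D$.
\end{proof}

The next lemma makes a map into $\ell_p^I(X)$ almost invariant under a finite group, separately in each summand. The error does not depend on $I$. The idea of deriving such Ramsey type statements from concentration of measure is due to Gromov and Milman \cite{GM}; see also \cite{MR}. We write $d$ for the normalized Hamming distance on a product of $M$ finite sets, that is, for the proportion of coordinates in which two points differ.

\begin{lem}\label{L:2.5}
Let a finite group $\G$ act on a finite set $\Theta$, and let $\cP$ be an orbit of the diagonal action on $\Theta\times\Theta$. Let $1\le p<\infty$, let $I$ be finite and let $A,L\ge1$. Suppose that for each $M\in\N$ we have a map $\Phi_M:\Theta^M\to\ell_p^I(X)$ with
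\begin{equation}\label{E:2.7}
\|\Phi_M(\vartheta)-\Phi_M(\vartheta')\|\le L\max\{A\,d(\vartheta,\vartheta')^{1/p},1\}.
\end{equation}
Then there are $M\in\N$ and $\gamma_1,\dots,\gamma_M\in\G$ such that the map
\[
G(\theta)=(G_i(\theta))_{i\in I}=\Phi_M(\gamma_1\theta,\dots,\gamma_M\theta),\quad\theta\in\Theta,
\]
has the following property. If $v_i^-$ and $v_i^+$ are the minimum and the maximum of $\|G_i(\theta)-G_i(\theta')\|$ over $(\theta,\theta')\in\cP$, then
\begin{equation}\label{E:2.8}
\|v^+-v^-\|_p\le6L\,|\cP| .
\end{equation}
\end{lem}

\begin{proof}
Give $\G^M$ the uniform probability. For $\gamma\in\G^M$ let $G^\gamma$ be the map defined in the statement, and for $e=(\theta,\theta')\in\cP$ put
\[
\Psi_e(\gamma)=\big(\|G^\gamma_i(\theta)-G^\gamma_i(\theta')\|\big)_{i\in I}\in\ell_p^I .
\]
Multiplying all coordinates of $\gamma$ on the right by one element of $\G$ preserves the probability. Hence the random vectors $\Psi_e$, $e\in\cP$, all have the same distribution. Their values lie in the ball of radius $LA$ in $\ell_p^I$. This ball is covered by $K$ balls of radius $1$, where $K$ does not depend on $M$. So for each $M$ there is $v\in\ell_p^I$ such that every set
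\[
\Omega_e=\{\gamma:\|\Psi_e(\gamma)-v\|_p\le1\},\quad e\in\cP,
\]
has probability at least $1/K$.

By concentration of measure for the Hamming distance \cite{Le}, if $M$ is large enough, then the $A^{-p}$-neighborhood of any subset of $\G^M$ of probability at least $1/K$ has probability greater than $1-1/|\cP|$. Thus some $\gamma$ lies within distance $A^{-p}$ of each $\Omega_e$. If $d(\gamma,\gamma')\le A^{-p}$, then \eqref{E:2.7} gives $\|\Psi_e(\gamma)-\Psi_e(\gamma')\|_p\le2L$. Therefore $\|\Psi_e(\gamma)-v\|_p\le3L$ for all $e\in\cP$. Since $v^+-v^-\le2\sum_e|\Psi_e(\gamma)-v|$ coordinatewise, \eqref{E:2.8} follows.
\end{proof}

We turn to the ingredients of Theorem \ref{T:1.4}. Up to isomorphism, the separable infinite dimensional $\cL_p$-spaces, $2<p<\infty$, are the complemented subspaces of $L_p$ which are not isomorphic to a Hilbert space. The following results are due to Ribe, to Haydon, Odell and Schlumprecht, and to Johnson and Odell.

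\begin{thm}\label{T:2.6}
Let $2<p<\infty$.

{\em (i)} \cite{Ri} A Banach space which is uniformly homeomorphic to an $\cL_p$-space is an $\cL_p$-space.

{\em (ii)} \cite{HOS} A subspace of $L_p$ either embeds isomorphically into $\ell_p\oplus\ell_2$ or contains an isomorphic copy of $\ell_p(\ell_2)$.

{\em (iii)} \cite{JO} An infinite dimensional $\cL_p$-space which embeds into $\ell_p\oplus\ell_2$ is isomorphic to a complemented subspace of $X_p$. If it has an unconditional basis, then it is isomorphic to $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$.
\end{thm}

The next lemma is known in substance. It combines the change of density of Johnson and Jones \cite{JJ} with the decomposition method for sums of Rosenthal's type, see \cite{JO}. We include the short proof.

\begin{lem}\label{L:2.7}
Let $Y$ be isomorphic to a complemented subspace of $X_p$. Then there are a bounded positive sequence $v$ and a projection $P$ on $X_{p,v}$ which is bounded both for $\|\cdot\|$ and for $|\cdot|_v$, and whose range is isomorphic to $Y$. Moreover, $Y\oplus X_p$ is isomorphic to $X_p$.
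\end{lem}

\begin{proof}
Let $w$ satisfy \eqref{E:1.2} and let $P$ be a bounded projection on $X_{p,w}$ with range $Y$. The lattice $X_{p,w}$ is $2$-convex with constant $1$. By the factorization theorems of Krivine and Maurey (see \cite[Sections 1.d and 1.f]{LT} and \cite{Ma}), for every operator $S:X_{p,w}\to\ell_2$ there is a nonnegative sequence $u$ such that
\[
|x|_u\le\|x\|\quad\text{and}\quad\|Sx\|\le K_G\|S\|\,|x|_u\quad\text{for all }x,
\]
where $K_G$ is Grothendieck's constant. Starting from $u^0=w$, we obtain inductively sequences $u^k$ with $|x|_{u^k}\le\|x\|$ and $|Px|_{u^k}\le K_G\|P\|\,|x|_{u^{k+1}}$. Define $v$ by $v_n^2=\sum_{k\ge0}2^{-k-1}(u_n^k)^2$. Then $2^{-1/2}|x|_w\le|x|_v\le\|x\|$, so $X_{p,v}$ and $X_{p,w}$ coincide and have equivalent norms. Also $|Px|_v\le\sqrt2K_G\|P\|\,|x|_v$.

Let $Z$ be the space of sequences $(x_k)$ in $X_{p,v}$ for which the norm
\[
\Big(\sum_k\|x_k\|^p\Big)^{1/p}+\Big(\sum_k|x_k|_v^2\Big)^{1/2}
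\]
is finite. Since $p>2$, this space is isomorphic to $X_{p,v'}$, where $v'$ repeats each term of $v$ infinitely often. We have $\inf_nv_n=0$, because $X_p$ is not isomorphic to $\ell_2$. So $v'$ satisfies \eqref{E:1.2}, and $Z$ is isomorphic to $X_p$. Applying $P$ to each $x_k$ defines a bounded projection of $Z$ onto the space $Z_Y$ of sequences with terms in $Y$. The shift shows that $Z_Y$ is isomorphic to $Y\oplus Z_Y$. Hence $Z$ is isomorphic to $Y\oplus Z$.
\end{proof}

For $z\in X_{p,v}$ and $\vp>0$ we define the seminorm
\[
K_\vp(z)=\inf\big\{\|a\|+\vp^{-1}|b|_v:\ a,b\in X_{p,v},\ z=a+b\big\}.
\]
A unit vector $e_n$ with $v_n=\vp\le1$ satisfies $\|e_n\|\le2$, $|e_n|_v=\vp$ and $K_\vp(e_n)\ge1$. The final ingredient says that a uniform homeomorphism preserves the existence of weakly null sequences of this kind.

\begin{prop}\label{P:2.8}
Let $P$ be a projection on $X_{p,v}$ which is bounded for $\|\cdot\|$ and for $|\cdot|_v$. Assume that its range $Y$ is uniformly homeomorphic to $X_p$. Then there are $C,c>0$ such that for every $\vp\in\{1/k:k\in\N\}$ there is a weakly null sequence $(z_n)$ in $Y$ with
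\begin{equation}\label{E:2.9}
\|z_n\|\le C,\quad|z_n|_v\le C\vp\quad\text{and}\quad K_\vp(z_n)\ge c\quad\text{for all }n .
\end{equation}
\end{prop}

\begin{proof}
Let $X=X_{p,w}$, where $w$ takes its values in $\{1/k:k\in\N\}$ and takes each of them infinitely often. Then $X$ is isomorphic to $X_p$. Let $\varphi:X\to Y$ be a uniform homeomorphism, and let $L$ be such that $\varphi$ and $\psi=\varphi^{-1}$ are $L$-coarse Lipschitz. They remain $L$-coarse Lipschitz if their targets are given the Hilbert norms $|\cdot|_v$ and $|\cdot|_w$. Let $\kappa\ge1$ bound $P$ in both norms, and put
\[
C=7c_pL,\qquad c=\frac1{16\kappa c_pL}.
\]

Fix $\vp$. From now on $n$ runs through the indices with $w_n=\vp$. Let $\beta$ be given by Corollary \ref{C:2.3} for $X$, $L$ and $\delta=\vp$. We first apply Corollary \ref{C:2.3} to $\psi$, with $\delta=\vp\beta/(32L)$. It gives a ball $B(m,r)$ in $Y$, with $r\ge64L^2/\beta$, such that
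\begin{equation}\label{E:2.10}
\limsup_n|\psi(y+b_n)-\psi(y)|_w\le c_pL\limsup_n|b_n|_v+\frac{\vp\beta r}{32L}
\end{equation}
for all $y\in B(m,r)$ and all weakly null sequences $(b_n)$ in $rB_Y$. Next we apply Corollary \ref{C:2.3} to $\varphi$ and the ball $B(\psi(m),r/(4L))$. It gives a smaller ball, which we write as $B(x,2t)$, such that
\begin{equation}\label{E:2.11}
8L\le\frac{\beta r}{8L}\le t\le\frac r{8L}
\end{equation}
and, since $(te_n)$ is weakly null and $\|te_n\|\le2t$,
\[
\limsup_n|\varphi(x+te_n)-\varphi(x)|_v\le c_pL\vp t+2\vp t\le3c_pL\vp t .
\]

The points $y_n=\varphi(x+te_n)$ lie in $B(m,r/4)\cap B(\varphi(x),2Lt)$. Since $Y$ is reflexive, we may pass to a subsequence which converges weakly to a point $y$ of this set. Put $u_n=y_n-y$. Then $(u_n)$ is weakly null, $\|u_n\|\le4Lt$, and $\limsup_n|u_n|_v\le6c_pL\vp t$. It suffices to prove that $K_\vp(u_n)\ge ct$ for all large $n$, because then a tail of $(u_n/t)$ satisfies \eqref{E:2.9}.

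Suppose not. After passing to a subsequence, $u_n=a_n+b_n$ with $\|a_n\|\le ct$ and $|b_n|_v\le c\vp t$, and $(a_n)$ converges weakly. Subtract the weak limits from $(a_n)$ and $(b_n)$, and apply $P$. In this way we may assume that $(a_n)$ and $(b_n)$ are weakly null sequences in $Y$ with
\[
u_n=a_n+b_n,\qquad\|a_n\|\le2\kappa ct,\qquad|b_n|_v\le2\kappa c\vp t .
\]
Note that $\|b_n\|\le5Lt\le r$. The coordinate functionals of $X$ satisfy $|e_n^*(\xi)|\le\min\{\|\xi\|,\vp^{-1}|\xi|_w\}$ for $\xi\in X$. Since $\psi(y_n)=x+te_n$, we deduce from \eqref{E:2.10} and \eqref{E:2.11} that
\begin{align*}
t&=\lim_ne_n^*\big(\psi(y_n)-\psi(y)\big)\\
&\le\limsup_n\|\psi(y_n)-\psi(y+b_n)\|+\vp^{-1}\limsup_n|\psi(y+b_n)-\psi(y)|_w\\
&\le L\max\{2\kappa ct,1\}+2\kappa c\,c_pLt+\frac{\beta r}{32L}\le\frac t8+\frac t8+\frac t4 .
\end{align*}
This contradiction completes the proof.
\end{proof}

We can now prove the results stated in the introduction.

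\begin{proof}[Proof of Theorem \ref{T:1.2}]
We may assume that $X\ne\{0\}$.

(i) Suppose that $g:L_p\to\ell_p(X)$ is a coarse Lipschitz embedding with constant $L$. After decreasing $s$ we may assume that $s>p$ and that \eqref{E:2.1} holds. Fix $n$ with $2TL^2n^{1/s-1/p}<1$. Let $\Theta=\{-1,1\}^n$, let $\G$ be the group of signed permutations, and let $\cP$ be the set of all pairs $(\theta,\theta^j)$. This set is an orbit of $\G$.

Apply Lemma \ref{L:2.4} with $\delta=1/(2L)$ to obtain $t\ge n$, $m$, $h$ and $I$. For $M\in\N$ divide $[0,1]$ into intervals $J_{a,k}$ of equal length, where $1\le a\le M$ and $1\le k\le n$. By the intermediate value theorem there are functions $r_{a,k}\perp h$ with $|r_{a,k}|=\mathbf 1_{J_{a,k}}$. For $\vartheta=(\vartheta_a)\in\Theta^M$ put
\[
x_\vartheta=m+t\sum_{a,k}\vartheta_a(k)\,r_{a,k}\quad\text{and}\quad\Phi_M(\vartheta)=P_Ig(x_\vartheta).
\]
Then \eqref{E:2.7} holds with $A=2t$. Let $G$, $v^-$ and $v^+$ be given by Lemma \ref{L:2.5}, and write $x(\theta)$ for the function $x_\vartheta$ with $\vartheta=(\gamma_1\theta,\dots,\gamma_M\theta)$.

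We have $\|x(\theta)-x(\theta^j)\|_p=2tn^{-1/p}$. Hence $\|v^-\|_p\le2Ltn^{-1/p}$, and by \eqref{E:2.8}
\[
\|v^+\|_p\le2Ltn^{-1/p}+6L|\cP| .
\]
On the other hand $\|x(\theta)-x(-\theta)\|_p=2t$. So, by Lemma \ref{L:2.4},
\[
\|G(\theta)-G(-\theta)\|\ge\frac{2t}L-L-2\delta t=\frac tL-L\quad\text{for all }\theta .
\]
For each $i\in I$, inequality \eqref{E:2.1} and $p<s$ give
\[
\E\|G_i(\theta)-G_i(-\theta)\|^p\le\big(Tn^{1/s}v_i^+\big)^p .
\]
Summing over $i$ we obtain
\[
\frac tL-L\le Tn^{1/s}\|v^+\|_p\le2TLn^{1/s-1/p}\,t+6TLn^{1/s}|\cP| .
\]
Since $t$ can be taken arbitrarily large while $n$ and $\cP$ stay fixed, this contradicts the choice of $n$.

(ii) Since $X$ is superreflexive, we may assume that its norm is uniformly smooth. Suppose that $\varphi:L_p\oplus_1W\to\ell_p(X)$ is a uniform homeomorphism, where $W$ is a Banach space. Let $Q$ be the projection onto the first summand, and let $L$ be such that $\varphi$ and $\varphi^{-1}$ are $L$-coarse Lipschitz. Fix $n$ with $n^{1/q-1/p}>4\pi\Gamma L^2$, and let $N$ be as in \eqref{E:2.2}. Let $\Theta=\Z_N^n$, let $\G$ be generated by the translations and the permutations of coordinates, and let $\cP$ be the set of all pairs $(\theta,\theta+\frac N2e_j)$. Again $\cP$ is an orbit of $\G$.

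Since $p>2$, we can regard $Q\circ\varphi^{-1}$ as a coarse Lipschitz map into $L_2$. Apply Corollary \ref{C:2.2} to it with $\delta=1/(6Ln)$, to obtain $r$, $m$ and $I$. We put $t=r/(3L)$ and may assume that $t>2Ln+N$. With $z_0=\varphi^{-1}(m)$ define
\begin{align*}
g(x)&=\varphi(z_0+x)\quad\text{for }x\in L_p,\\
f(y)&=Q(\varphi^{-1}(y)-z_0)\quad\text{for }y\in\ell_p(X).
\end{align*}
These maps are $L$-coarse Lipschitz, $f\circ g=\id$, and $g$ maps $tB_{L_p}$ into $B(m,r/3)$.

Let $x,x'\in tB_{L_p}$, and put $y=g(x)$, $y'=g(x')$ and $y''=y'+(\id-P_I)(y-y')$. Then $y-y''=P_I(y-y')$, and Corollary \ref{C:2.2} applies to $y'$ and $u=y''-y'$. Thus $x-x'=\big(f(y)-f(y'')\big)+\big(f(y'')-f(y')\big)$, where
\begin{align*}
\|f(y)-f(y'')\|_p&\le L\max\{\|P_I(y-y')\|,1\},\\
\|f(y'')-f(y')\|_2&\le\delta r=\frac t{2n}.
\end{align*}
If $x-x'$ is supported on a set of measure $1/n$, we integrate over this set and use H\"older's inequality to get
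\begin{equation}\label{E:2.12}
\|x-x'\|_1\le n^{1/p-1}L\max\big\{\|P_I(g(x)-g(x'))\|,1\big\}+\frac t{2n}.
\end{equation}

For $M\in\N$ divide $[0,1]$ into intervals $J_{a,k,l}$ of equal length, where $1\le a\le M$, $1\le k\le n$ and $l\in\Z_N$. For $\vartheta\in\Theta^M$ put
\[
x_\vartheta=t\sum_{a,k,l}\cos\Big(\frac{2\pi(l+\vartheta_a(k))}N\Big)\mathbf 1_{J_{a,k,l}}
\quad\text{and}\quad\Phi_M(\vartheta)=P_Ig(x_\vartheta).
\]
Then \eqref{E:2.7} holds with $A=2t$. Let $G$, $v^-$ and $v^+$ be given by Lemma \ref{L:2.5}, and define $x(\theta)$ as in part (i).

If $(\theta,\theta')\in\cP$, then for each $a$ the points $\gamma_a\theta$ and $\gamma_a\theta'$ differ in exactly one coordinate, and there they differ by $N/2$. So $x(\theta)-x(\theta')$ is supported on a set of measure $1/n$. Its $L_1$-norm is at least $t/n$, because the average of $|\cos(2\pi l/N)|$ over $l\in\Z_N$ is at least $\frac12$. Since $t>2Ln$, it follows from \eqref{E:2.12} that $\|G(\theta)-G(\theta')\|\ge tn^{-1/p}/(2L)$. This is also a lower bound for $\|v^+\|_p$, and by \eqref{E:2.8}
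\[
\|v^-\|_p\ge\frac{tn^{-1/p}}{2L}-6L|\cP| .
\]

If $\epsilon\in\{-1,0,1\}^n$, then $|x(\theta+\epsilon)-x(\theta)|\le2\pi t/N$ pointwise. Hence $\|G(\theta+\epsilon)-G(\theta)\|\le2\pi Lt/N$. For each $i\in I$, inequality \eqref{E:2.2} and $q<p$ give
\[
n^{1/q}v_i^-\le\Gamma N\big(\E\|G_i(\theta+\epsilon)-G_i(\theta)\|^p\big)^{1/p}.
\]
We take $p$-th powers and sum over $i$ to obtain $n^{1/q}\|v^-\|_p\le2\pi\Gamma Lt$. Therefore
\[
\frac{n^{1/q-1/p}}{2L}\le2\pi\Gamma L+\frac{6Ln^{1/q}|\cP|}t .
\]
For large $t$ this contradicts the choice of $n$.

The last assertion of the theorem is the case $X=\ell_2$ of (i) and (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1.3}]
The space $L_p(X)$ contains a complemented copy of $L_p$. So Theorem \ref{T:1.2} applies unless $p>2$ and $X$ is not superreflexive. In that case $\dz(X)>\omega$ by \cite{La1}, and \eqref{E:1.1} gives $\sz(L_p(X))>\omega$. Since $\sz(\ell_p(X))\le\omega$ by \cite{Br}, the conclusion follows from \cite{GKL}.
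\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1.4}]
Let $Y$ be uniformly homeomorphic to $X_p$. Then $Y$ is separable, and it is an $\cL_p$-space by Theorem \ref{T:2.6} (i). It coarse Lipschitz embeds into $\ell_p\oplus\ell_2$, so by Theorem \ref{T:1.1} (iii) it contains no copy of $\ell_p(\ell_2)$. By Theorem \ref{T:2.6} (ii) and (iii), it is isomorphic to a complemented subspace of $X_p$. By Lemma \ref{L:2.7} we may therefore assume that $Y\subset X_{p,v}$ is as in Proposition \ref{P:2.8}.

We show that $X_p$ is isomorphic to a complemented subspace of $Y$, using block projections as in \cite{Ro}. Let $w$ be as in the proof of Proposition \ref{P:2.8}, and let $\eta=c/4$. The sequences in \eqref{E:2.9} are weakly null. So we can choose inductively vectors $z_i\in Y$ and disjoint finite sets $E_i\subset\N$ such that $z_i'=z_i\mathbf 1_{E_i}$ satisfies
\[
\|z_i-z_i'\|\le2^{-i}\eta,\quad\|z_i'\|\le C,\quad|z_i'|_v\le Cw_i,\quad K_{w_i}(z_i')\ge c/2 .
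\]
By the Hahn--Banach theorem there are linear functionals $\zeta_i$ on $X_{p,v}$ with
\[
\zeta_i(z_i')=1\quad\text{and}\quad|\zeta_i(z)|\le\frac2c\min\{\|z\|,w_i^{-1}|z|_v\}\quad\text{for all }z .
\]
Define $S':X_{p,w}\to X_{p,v}$ and $V:X_{p,v}\to X_{p,w}$ by
\[
S'a=\sum_ia_iz_i'\quad\text{and}\quad Vz=\big(\zeta_i(z\mathbf 1_{E_i})\big)_i .
\]
Since the sets $E_i$ are disjoint, $\|S'a\|_p\le C\|a\|_p$ and $|S'a|_v\le C|a|_w$. Since $p>2$, we have $\sum_i\|z\mathbf 1_{E_i}\|^p\le\|z\|^p$. Hence $\|Vz\|_p\le\frac2c\|z\|$ and $|Vz|_w\le\frac2c|z|_v$, which gives $\|V\|<4/c$. Clearly $VS'=\id$.

The operator $S:X_{p,w}\to Y$, $Sa=\sum_ia_iz_i$, satisfies $\|S-S'\|\le\eta$. So $\|VS-\id\|<1$, and $VS$ is invertible. Thus $S$ is an isomorphic embedding, and $S(VS)^{-1}V|_Y$ is a projection of $Y$ onto its range.

We have shown that $Y$ is isomorphic to $X_p\oplus W$ for some space $W$. By \eqref{E:1.2}, $X_p$ is isomorphic to its square. Hence $Y$ is isomorphic to $X_p\oplus Y$, and this space is isomorphic to $X_p$ by Lemma \ref{L:2.7}.
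\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1.5}]
(i) The five spaces are pairwise non-isomorphic. So every pair containing $\ell_p$ or $X_p$ is covered by Theorem \ref{T:1.1} (ii) or Theorem \ref{T:1.4}. Both $\ell_p(\ell_2)$ and $L_p$ contain $\ell_p(\ell_2)$, so Theorem \ref{T:1.1} (iii) separates them from $\ell_p\oplus\ell_2$. The remaining pair is covered by Theorem \ref{T:1.2}.

(ii) As at the beginning of the previous proof, such a space is an $\cL_p$-space which embeds into $\ell_p\oplus\ell_2$. By Theorem \ref{T:2.6} (iii) it is isomorphic to $\ell_p$, $\ell_p\oplus\ell_2$ or $X_p$. Part (i) excludes the first and the last possibility.
\end{proof}

The strict inequalities $s>p$ and $q<p$ in Theorem \ref{T:1.2} cannot be relaxed. Indeed, $X=L_p$ has type $\min\{p,2\}$ and cotype $\max\{p,2\}$, and for this space both $\ell_p(X)$ and $L_p(X)$ are isomorphic to $L_p$. Our proof of part (ii) uses the surjectivity of the homeomorphism, and we do not know whether $L_p$ coarse Lipschitz embeds into $\ell_p(\ell_2)$ when $p>2$.

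Finally, let $2<p<\infty$. The proof of Corollary \ref{C:1.5} shows that any space uniformly homeomorphic to $\ell_p\oplus\ell_2$ is isomorphic to a complemented subspace of $X_p$, and is not isomorphic to $\ell_p$, $\ell_2$ or $X_p$. So $\ell_p\oplus\ell_2$ has a unique uniform structure provided that every infinite dimensional complemented subspace of $X_p$ is isomorphic to $\ell_p$, $\ell_2$, $\ell_p\oplus\ell_2$ or $X_p$. Johnson and Odell \cite{JO} proved this for subspaces with an unconditional basis. We have not been able to prove it in general.

\end{document}
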